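\documentclass[12pt]{amsart}

\usepackage{amssymb}
\usepackage[hidelinks]{hyperref}

\newtheorem*{Main}{Main Theorem}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Additive quasi-isometries and tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a geodesic metric space quasi-isometric to a graph $H$ of
tree-width at most two is $(1,K)$-quasi-isometric to a graph obtained from $H$
by subdividing and contracting edges.  This extends the theorem of
Papasoglu--Swenson on cacti and applies to all graphs with no fat $K_4$-minor.
For tree-width $k$ the multiplicative constant can still be removed if the
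width may grow to a function of $k$, and for large $k$ some growth is
unavoidable.  We also construct a graph, quasi-isometric to a planar graph,
which is not $(1,K)$-quasi-isometric to any graph excluding a finite minor.
Each of the last two results disproves a conjecture of Nguyen--Scott--Seymour.
\end{abstract}

\maketitle

\section{Introduction}

Graphs may be infinite, and carry the path metric in which edges have length
one.  A map $\phi:X\to Y$ is an \emph{$(L,A)$-quasi-isometry} if
\[
 L^{-1}d_X(x,y)-A\leq d_Y(\phi(x),\phi(y))\leq L\,d_X(x,y)+A
\]
for all $x,y\in X$, and its image is $A$-dense.  It is \emph{additive} if
$L=1$.  A \emph{$c$-fat $F$-minor} consists of a connected set for each vertex
of the graph $F$ and a path for each edge, joining the sets of its ends, such
that any two of these sets and paths which are not required to meet are at
distance at least $c$.

A space quasi-isometric to a tree is additively quasi-isometric to a tree, by
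work of Chepoi--Dragan--Newman--Rabinovich--Vax\`es \cite{CDNRV} and Kerr
\cite{Kerr}; see also \cite{BS}.  Papasoglu--Swenson \cite{PS} obtained the same
conclusion for cacti.  In view of the characterization of Fujiwara--Papasoglu
\cite{FP}, their theorem says that a geodesic space with no $c$-fat theta curve
is $(1,K(c))$-quasi-isometric to a cactus.

Nguyen--Scott--Seymour \cite[Conjecture~1.2]{NSS} proposed a general principle:
if a class $\mathcal G$ of connected graphs is closed under contraction and
subdivision, then a graph $(L,A)$-quasi-isometric to a member of $\mathcal G$
is $(1,K)$-quasi-isometric to a member of $\mathcal G$, with $K$ depending only
on $\mathcal G,L,A$.  They proved it for bounded path-width and for outerplanar
graphs.  They left it open for planar graphs, where the question is due to
Georgakopoulos, and for tree-width at most $k$, already when $k=2$.  Even the
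weaker assertion that tree-width two leads additively to \emph{some} bounded
tree-width is a conjecture of theirs \cite[Conjecture~1.6]{NSS}.
Davies--Hatzel--Hickingbotham \cite{DHH} showed that changing the edge lengths
of the given graph does not always suffice, but this does not decide the
principle.

In a related direction, Georgakopoulos--Papasoglu \cite{GP} asked for which $F$
a graph with no fat $F$-minor is additively quasi-isometric to a graph with no
$F$-minor.  Chakraborty--Vax\`es \cite{CV} recently proved this for $F=K_{2,t}$,
and additive statements also accompany the coarse Erd\H os--P\'osa theorem of
\cite{ABBD}.  The proofs in \cite{PS,CV} use the fact that every geodesic is
covered by boundedly many geodesics issuing from a basepoint.  As noted in
\cite{CV}, this fails in tree-width two.

We treat all graphs of bounded tree-width.

\begin{Main}
Let $X$ be a geodesic metric space which is $(L,A)$-quasi-isometric to a
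connected graph $H$ of tree-width at most $k$.  There is $K=K(k,L,A)$ such that
the following hold.
\begin{enumerate}
\item If $k\leq2$, then $X$ is $(1,K)$-quasi-isometric to a graph obtained from
$H$ by subdividing and contracting edges.
\item For every $k$, the space $X$ is $(1,K)$-quasi-isometric to a graph of
tree-width at most $\kappa(k)$, where $\kappa(k)$ depends only on $k$.
\end{enumerate}
\end{Main}

Part (1) establishes the principle for every class of graphs of tree-width at
most two.  Taking $H$ to be the cactus given by \cite{FP} recovers the theorem
of \cite{PS}.  Part (2) extends \cite[Conjecture~1.6]{NSS} to all $k$.

The next two theorems show that the principle is false in general, that the
width in (2) has to grow, and that (2) has no analogue for planar graphs.  Note
that contracting a matching is a $(2,1)$-quasi-isometry.

\begin{Thm}\label{T:planar}
There is a connected graph $G$, which becomes planar on contracting a matching,
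such that every graph additively quasi-isometric to $G$ contains all finite
graphs as minors.
\end{Thm}

\begin{Thm}\label{T:width}
For every sufficiently large $k$ there is a connected graph $G$, which has
tree-width at most $k$ after contracting a matching, but is not additively
quasi-isometric to any graph of tree-width at most $k$.
\end{Thm}

In the corollaries we use Thomas' theorem \cite{Th} that a graph has tree-width
at most $k$ if all its finite subgraphs do.

\begin{Cor}\label{C:fat}
A connected graph with no $c$-fat $K_4$-minor is $(1,K(c))$-quasi-isometric to
a graph with no $K_4$-minor.  The corresponding statement fails for every
finite non-planar graph $F$ in place of $K_4$.  Thus, for $t\geq3$, it holds
for $K_t$ exactly when $t\leq4$.
\end{Cor}

\begin{proof}
Albrechtsen--Jacobs--Knappe--Wollan \cite{AJKW} proved that a graph with no
$c$-fat $K_4$-minor is quasi-isometric to a graph with no $K_4$-minor, with
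constants depending only on $c$.  The latter graph has tree-width at most two,
so part (1) applies.  If $F$ is not planar, the graph of Theorem~\ref{T:planar}
has no $3$-fat $F$-minor, since such a minor would survive the contraction of
the matching.  The case of $K_3$ is the known case of trees; see \cite{PS}.
\end{proof}

\begin{Cor}\label{C:dichotomy}
Let $\mathcal F$ be a family of finite graphs, and let $\mathcal G$ be the
class of connected graphs with no minor in $\mathcal F$.  The following are
equivalent.
\begin{enumerate}
\item Some member of $\mathcal F$ is planar.
\item There is a finite graph $F$ such that every graph quasi-isometric to a
member of $\mathcal G$ is additively quasi-isometric to a graph with no
$F$-minor.
\end{enumerate}
\end{Cor}

\begin{proof}
Excluding a planar graph bounds the tree-width \cite{RS}, and then part (2) of
the Main Theorem applies.  If no member of $\mathcal F$ is planar, then
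$\mathcal G$ contains all connected planar graphs, and Theorem~\ref{T:planar}
applies.
\end{proof}

For tree-width two we extend $H$ to a $2$-tree and cut it into blocks.  Inside a
block geodesics follow one of two tracks, along which errors telescope.  Across
a whole block only the distance to the root matters, and we preserve this
exactly.  A bounded correction at each vertex then removes shortcuts.  For
larger width we add boundedly many copies of each vertex, arranged in forests of
near-geodesics.  In both counterexamples it costs one unit to turn at a crossing
of two geodesics.  If the corresponding geodesics in the target graph meet, then
turning is free and the error accumulates.  If they do not, we find a forbidden
minor.

Several ideas come from earlier work.  Exact preservation of the distance to a
basepoint is used in \cite{CDNRV,PS,CV}, and induction by removing a geodesic is
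used in \cite{NSS}.  Our marking of trees from the root downwards is in the
spirit of Colcombet \cite{Col}, and the control of overlaps in
Section~\ref{S:arches} resembles that of Boja\'nczyk--Pilipczuk \cite{BP}.  The
Monge inequality for planar distances is classical; see \cite{FR}.  The
permutations in Lemma~\ref{L:monge} come from the Bruhat hypercubes of
Ellenberg--Libedinsky--Plaza--Simental--Williamson \cite{ELPSW}.

\section{Straight paths}\label{S:prelim}

We write $a=b\pm\delta$ for $|a-b|\leq\delta$.  The constants implicit in
$O(\cdot)$ are absolute, except in Section~\ref{S:bounded}, where they depend
on $k$.

\begin{Def}
A sequence $v_0,\ldots,v_n$ in a pseudometric space is \emph{$\delta$-straight}
if
\[
 d(v_i,v_j)+d(v_j,v_l)\leq d(v_i,v_l)+\delta\qquad(i\leq j\leq l).
\]
\end{Def}

This property passes to subsequences and to the reversed sequence.  It implies
$d(v_i,v_j)=t_j-t_i\pm\delta$ for $i\leq j$, where $t_i=d(v_0,v_i)$.
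Conversely, the existence of any numbers $t_i$ with this property implies
$3\delta$-straightness.

\begin{Lem}\label{L:insert}
If consecutive terms of a $C$-straight sequence are joined by $C$-straight
sequences, the concatenation is $O(C)$-straight.
\end{Lem}

\begin{proof}
For $x$ in the piece from $v_i$ to $v_{i+1}$ put $t(x)=d(v_0,v_i)+d(v_i,x)$.
If $x'$ comes later in the same piece, then $d(x,x')=t(x')-t(x)\pm C$.  If $x'$
is in the piece from $v_j$ to $v_{j+1}$, where $j>i$, then $d(x,x')$ lies
between
\[
 d(v_i,v_{j+1})-d(v_i,x)-d(x',v_{j+1})
 \quad\text{and}\quad
 d(x,v_{i+1})+d(v_{i+1},v_j)+d(v_j,x').
\]
Both bounds equal $t(x')-t(x)+O(C)$.
\end{proof}

Let $X$ and $H$ be as in the Main Theorem.  Choose a quasi-isometry
$\iota:V(H)\to X$ with constants depending on $L,A$, and put
\[
 d(x,y)=2\bigl\lceil d_X(\iota x,\iota y)/2\bigr\rceil .
\]
This is a pseudometric on $V(H)$ with even values.

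\begin{Lem}\label{L:straight}
There is an even integer $\delta=\delta(L,A)>0$ such that $\iota(V(H))$ is
$\delta$-dense, adjacent vertices satisfy $d(x,y)\leq\delta$, and any two
vertices are joined by a $\delta$-straight path of $H$.
\end{Lem}

\begin{proof}
Only the last assertion needs proof.  Take points at most one apart along a
geodesic $\gamma$ from $\iota x$ to $\iota y$.  Choose vertices whose images are
near these points, starting with $x$ and ending with $y$, and join consecutive
ones by shortest paths of $H$.  These paths have bounded length.  Hence we get a
walk $(v_i)$ with $\iota v_i$ uniformly close to $\gamma(t_i)$ for some
non-decreasing $t_i$.  This walk is straight with a bounded constant, and so is
the path obtained by erasing its loops.
\end{proof}

An \emph{emulator} is a connected graph $E$, containing the vertices of $H$,
with non-negative integer edge weights of size $O(\delta)$, such that every
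vertex is within $O(\delta)$ of $V(H)$ and
\[
 d_E(x,y)=d(x,y)+O(\delta)\qquad(x,y\in V(H)).
\]
Replace each edge of weight $n\geq1$ by a path of length $n$, and contract the
edges of weight zero.  The resulting graph is $(1,O(\delta))$-quasi-isometric to
$X$, and its tree-width is at most the larger of $2$ and that of $E$.  It
therefore suffices to construct emulators.

\section{Tree-width two}\label{S:two}

\subsection{Lengths in a $2$-tree}

Suppose that $H$ has tree-width at most two and at least one edge.  Working down
a rooted tree-decomposition, we extend $H$ to a \emph{$2$-tree} $H^+$ on the same
vertices.  Thus $H^+$ is built in stages from a root edge $r_1r_0$, and each new
vertex is \emph{attached} to an existing edge, that is, joined to both its ends.
Edges not in $H$ are called \emph{virtual}.

Direct the root edge towards $r_0$.  If $x$ is attached to $e$, direct the two
new edges away from $x$ and call them \emph{children} of $e$.  This makes the
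set of edges a rooted tree.  A vertex is \emph{below} $e$ if it is attached to
$e$ or to a descendant of $e$.  The ends of $e$ separate the vertices below $e$
from all the others.  A vertex below $e$ has directed paths to both ends of $e$
which do not use $e$, and there is no directed path back.

Let $\Lambda$ be a large even multiple of $\delta$, to be fixed at the end.  No
implicit constant will depend on it.  For a walk $P=v_0\ldots v_n$ in $H^+$ put
\[
 \ell(P)=\max_{i_0<\dots<i_m}\ \sum_{j=1}^m
 \bigl(d(v_{i_{j-1}},v_{i_j})-\delta\bigr)
 +\Lambda\cdot\#\{\text{virtual edges of }P\},
\]
where $m=0$ is allowed and edges are counted with multiplicity.  Then $\ell(P)$
is even and non-negative, is unchanged by reversal, and does not increase when a
loop is erased.  Joining two subsequences, or splitting one at the junction,
gives
\begin{equation}\label{E:additive}
 \ell(PQ)=\ell(P)+\ell(Q)\pm\delta.
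\end{equation}
Moreover $\ell(P)\geq d(v_0,v_n)-\delta$, with an extra $\Lambda$ if $P$ uses a
virtual edge.  If $P$ is a $\delta$-straight path of $H$, the sum is bounded by
a telescoping one, and $\ell(P)\leq d(v_0,v_n)+\delta$.

An \emph{inner path} of $e$ is a path between its ends whose internal vertices
are all below $e$; the edge $e$ itself is one.  An \emph{expansion} of a path is
a walk obtained by replacing each edge by one of its inner paths.  For a
directed path $Q$, let $\ell^*(Q)$ be the minimum of $\ell$ over its expansions.
Then $\ell^*$ also satisfies \eqref{E:additive}.  Let $u(x,y)$ be the minimum of
$\ell^*$ over directed paths from $x$ to $y$, or $\infty$ if there are none.

\begin{Lem}\label{L:u}
For all vertices $x,y$,
\[
 d(x,y)=\min_p\bigl(u(x,p)+u(y,p)\bigr)+O(\delta).
\]
If $x$ is below $e=ab$, then $u(x,a)+u(x,b)\geq\ell^*(e)-\delta$.  If moreover
$x$ lies on an inner path $\Gamma$ of $e$, then
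$u(x,a)+u(x,b)\leq\ell(\Gamma)+\delta$.
\end{Lem}

\begin{proof}
If both edges of a path at an internal vertex point away from it, its two
neighbours are adjacent, and we may delete that vertex.  Repeating this shows
that every path from $x$ to $y$ is an expansion of the union of two directed
paths, from $x$ and $y$ to a common vertex.  The first assertion now follows
from the properties of $\ell$.

Expansions of directed paths from $x$ to $a$ and to $b$ combine to a walk from
$a$ to $b$ which visits only $a$, $b$ and vertices below $e$.  Erasing loops
leaves an inner path, which proves the second assertion.  Finally, the only
vertex of $\Gamma[x,a]$ reachable from $a$ by a directed path is $a$.  So
$\Gamma[x,a]$ is an expansion of a directed path from $x$ to $a$.  The same
holds for $\Gamma[x,b]$.
\end{proof}

\subsection{Weights on directed paths}

We first approximate $u$, allowing negative weights.  Given weights $w$, let
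$U(x,y)$ be the least weight of a directed path from $x$ to $y$.

\begin{Prop}\label{P:directed}
There are even integer weights $w$ on $H^+$ such that
$w(e)=\ell^*(e)+O(\delta)$ for every edge, with $w(r_1r_0)=\ell^*(r_1r_0)$, and
$U(x,y)=u(x,y)+O(\delta)$ whenever $u(x,y)$ is finite.
\end{Prop}

\begin{proof}
For an edge $e$ with an end $v$, let $u_e(x,v)$ be the minimum of $\ell^*$ over
directed paths from $x$ to $v$ not using $e$.  Define $U_e$ similarly.  If $x$
is below $e$ and $y$ is not, then
\begin{equation}\label{E:split}
 u(x,y)=\min_{v\in e}\bigl(u_e(x,v)+u(v,y)\bigr)\pm\delta,
\end{equation}
and the analogous identity for $U$ is exact.

\emph{Blocks.}  We mark edges from the root downwards, starting with the root
edge.  For a marked edge $g=ab$ put
\[
 f_a=u_g(\cdot,a),\qquad f_b=u_g(\cdot,b),\qquad \theta=f_a-f_b.
\]
Thus $\theta$ is finite below $g$, while $\theta(a)=-\infty$ and
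$\theta(b)=+\infty$.  An edge whose nearest marked proper ancestor is $g$ is
marked if the values of $\theta$ at its ends differ by at most $20\delta$.  The
\emph{bars} of $g$ are $g$ itself and the unmarked edges whose nearest marked
ancestor is $g$.  The \emph{block} of $g$ consists of the children of its bars.
The blocks partition the edges other than the root edge.

Call the end of a bar with the smaller value of $\theta$ its \emph{left} end.
Let $x$ be attached to a bar $pq$ with left end $p$.  Applying the argument of
\eqref{E:split} to $f_a$ and $f_b$ gives
\[
 \theta(p)-2\delta\leq\theta(x)\leq\theta(q)+2\delta.
\]
So if $xq$ is a bar of $g$, its left end is $x$, and in this case we put
$w(xp)=f_a(x)-f_a(p)$.  Symmetrically, if $xp$ is a bar of $g$, we put
$w(xq)=f_b(x)-f_b(q)$.  All other edges get weight $\ell^*$.

\emph{The estimate in a block.}  Let $g=e_0,e_1,\ldots,e_n$ be bars, each a
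child of the previous one.  Their left ends form a directed path to $a$, the
\emph{left track}, and their right ends form a directed path to $b$.  The only
other edges of the block leaving these vertices are $e_1,\ldots,e_n$.  If one of
these is directed from its left end $p$ to its right end $q$, then any directed
path $R$ in the block from $p$ to $a$ which starts with $pq$ satisfies
\begin{equation}\label{E:cross}
\begin{aligned}
 \ell^*(R)&\geq\ell^*(pq)+f_a(q)-\delta\\
 &\geq f_b(p)-f_b(q)+f_a(q)-2\delta>f_a(p)+18\delta.
\end{aligned}
\end{equation}
By \eqref{E:additive}, a path realizing $f_a$ from a vertex of the left track
therefore never leaves that track.  Hence on every subpath of the left track,
and likewise of the right one, $w=\ell^*\pm\delta$.  In particular
$w(e)=\ell^*(e)\pm\delta$ for each edge of the block.

Suppose that a directed path $Z$ leaves the left track at $p$, follows the right
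track, and returns at $p'$.  Extending it along the left track and using
\eqref{E:cross}, we get
\[
 \ell^*(Z)>f_a(p)-f_a(p')+17\delta,\qquad w(Z)\geq\ell^*(Z)-5\delta.
\]
So replacing $Z$ by the track from $p$ to $p'$ decreases both $w$ and $\ell^*$
of any directed path containing $Z$.  The same holds with left and right
exchanged.  Consequently a directed path in the block which minimizes $w$ or
$\ell^*$ between its ends consists of a first edge, at most two subpaths of
tracks, and at most one further bar.  On such a path $w=\ell^*+O(\delta)$.  This
proves:
\begin{itemize}
\item[$(*)$] the minima of $w$ and of $\ell^*$ over directed paths in one block,
with given ends, differ by $O(\delta)$.
\end{itemize}

\emph{Normalization.}  Put $h=u(\cdot,r_0)$.  If $x$ is the tail of an edge in
the block of $g$, let
\[
 \epsilon(x)=h(x)-\min_{v\in g}\bigl(U_g(x,v)+h(v)\bigr).
\]
For this block put $\epsilon=0$ at the ends of $g$.  By $(*)$ and
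\eqref{E:split}, $\epsilon=O(\delta)$.  Replace each weight $w(xv)$ in the block
by $w(xv)+\epsilon(x)-\epsilon(v)$.  This preserves $(*)$, and now
$h(x)=\min_v(w(xv)+h(v))$ for every $x\neq r_0$.  Hence
\begin{equation}\label{E:root}
 U(x,r_0)=h(x).
\end{equation}

\emph{Several blocks.}  Let $u(x,y)$ be finite.  List from the top the marked
edges $g_1,g_2,\ldots$ which have $x$ below them but not $y$.  If there are at
most two, a directed path from $x$ to $y$ passes through at most three blocks
and possibly the root edge.  The required estimate then follows from $(*)$ and
\eqref{E:additive}.

Otherwise let $g_2=pq$.  Both $p$ and $q$ are below $g_1$, and the function
$\theta$ of $g_1$ differs on them by at most $20\delta$.  By \eqref{E:split} for
$g_1$, the difference $u(p,y')-u(q,y')$ is the same for $y'=y$ and $y'=r_0$, up
to $O(\delta)$.  So there is a number $c$ with $u(v,y)=h(v)+c+O(\delta)$ for
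$v\in g_2$.  By the case already treated, the same holds for $U(v,y)$.  Now
\eqref{E:split} for $g_2$, together with \eqref{E:root}, shows that $u(x,y)$ and
$U(x,y)$ both equal $h(x)+c+O(\delta)$.
\end{proof}

\subsection{Removing shortcuts and virtual edges}

\begin{Thm}\label{T:two}
The edges of $H$ can be weighted so that $H$ is an emulator.
\end{Thm}

\begin{proof}
Take $w$ from Proposition~\ref{P:directed}.  Stage by stage we choose integers
$\eta(x)$, starting with $\eta(r_0)=\eta(r_1)=0$, so that the weights
\[
 w'(xv)=w(xv)+\eta(x)-\eta(v)
\]
are non-negative and no new vertex changes the distances between earlier ones.
Let $D$ be the path metric of $w'$.

\emph{Construction.}  For $x$ attached to $ab$, the requirements are
\[
 w'(xa)\geq0,\qquad w'(xb)\geq0,\qquad w'(xa)+w'(xb)\geq D(a,b).
\]
Let $\eta_0(x)$ be the least value of $\eta(x)$ satisfying them.  It is an
integer, since $w$ is even and so $D(a,b)\equiv\eta(a)+\eta(b)\pmod2$.  Call $x$
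\emph{tight} if $\eta(x)=\eta_0(x)$.  In that case one of the three inequalities
is an equality, and
\begin{equation}\label{E:tight}
 D(a,x)+D(x,b)=D(a,b).
\end{equation}

Some edges $e$ are given an inner path as a \emph{guide}.  A \emph{new guide}
for $e$ is an inner path $\Gamma$ with $\ell(\Gamma)=\ell^*(e)$.  The root edge
gets a new guide.  For $x$ attached to $ab$ we proceed as follows.
\begin{enumerate}
\item If $ab$ has a guide passing through $x$, put $\eta(x)=\eta_0(x)$.  The two
halves of this guide are inner paths of $xa$ and $xb$, and become their guides.
\item Otherwise put $\eta(x)=\max(0,\eta_0(x))$.  Give a new guide to each of
the edges $xv$, $v\in\{a,b\}$, for which $w'(xv)=D(x,v)$.
\end{enumerate}
A guide of $e$ other than $e$ itself contains exactly one vertex attached to
$e$.  So by \eqref{E:tight} and induction on the number of edges, the
$D$-lengths of the edges of any guide of $ab$ add up to $D(a,b)$.

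If $y\neq x$ was added no later than $x$, then
$D(x,y)=\min_v(w'(xv)+D(v,y))$.  By induction,
\begin{equation}\label{E:D}
 D(x,y)=\min_p\bigl(U'(x,p)+U'(y,p)\bigr),
\end{equation}
where $U'(x,p)=U(x,p)+\eta(x)-\eta(p)$.  We show that $\eta=O(\delta)$.

\emph{Lower bound.}  If $\eta(x)<0$, then $x$ is an internal vertex of a new
guide of some edge $e$, directed from $a$ to $b$.  Here $\eta(a)\geq0$ and
\[
 w'(e)=D(a,b)=D(x,a)+D(x,b)\leq U'(x,a)+U'(x,b).
\]
Thus $2\eta(x)\geq w(e)-U(x,a)-U(x,b)$.  This is at least $-O(\delta)$ by
Lemma~\ref{L:u} and Proposition~\ref{P:directed}.

\emph{Upper bound.}  If $\eta(x)>0$, then $x$ is tight.  Among the edges having
$x$ below them, let $e$, directed from $a$ to $b$, be the lowest whose tail is
not tight.  We count $r_1$ as not tight.  Then $\eta(a)=0$, and repeated use of
\eqref{E:tight} gives $D(x,a)+D(x,b)=D(a,b)$.  Put $\alpha=U'(x,a)$ and
$\beta=U'(x,b)$.  By \eqref{E:D},
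\[
 D(x,a)=\min(\alpha,\beta+D(a,b)),\qquad D(x,b)=\min(\beta,\alpha+D(a,b)).
\]
Hence either $\alpha+\beta=D(a,b)\leq w'(e)$, or one of $\alpha,\beta$ is zero.
In the first case
\[
 2\eta(x)\leq w(e)-U(x,a)-U(x,b)\leq O(\delta),
\]
again by Lemma~\ref{L:u} and Proposition~\ref{P:directed}.  In the second case a
non-trivial directed path of $w'$-weight zero starts at $x$.  Following such
paths, which must stop, we reach from any $x$ a vertex $z$ with $U'(x,z)=0$ and
$\eta(z)\leq O(\delta)$.  Since $u\geq0$, we get
$\eta(x)=\eta(z)-U(x,z)\leq O(\delta)$.

\emph{Conclusion.}  By \eqref{E:D} and Lemma~\ref{L:u}, $D=d+O(\delta)$.  A new
guide $\Gamma$ of $e=ab$ satisfies
\[
 \ell(\Gamma)=w'(e)+O(\delta)=D(a,b)+O(\delta)=d(a,b)+O(\delta).
\]
We fix $\Lambda$ so large that this rules out virtual edges.  Then all guides
lie in $H$.

Give each edge $xy$ of $H$ the weight $D(x,y)$.  We claim that the ends of every
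edge $ab$ of $H^+$ are joined in $H$ by a walk of weight $D(a,b)$.  For an edge
with a guide, use the guide.  If $x$ is attached to $ab$ and $xa$ has no guide,
then $D(x,a)=w'(xb)+D(b,a)$.  This forces $w'(xb)=D(x,b)$, so $xb$ has a guide,
and the claim follows by induction from the claim for $ab$.  Thus the weighted
graph $H$ has path metric $D$.
\end{proof}

\section{Bounded tree-width}\label{S:bounded}

In this section \emph{bounded} means bounded in terms of $k$.  Every induction
which increases a constant has bounded length.

Take a tree-decomposition of $H$ along a rooted tree $T$.  Replace each vertex
by one copy for each bag containing it, join its copies in adjacent bags, and
copy the edges within each bag.  Pull back $d$ and $\iota$.
Lemma~\ref{L:straight} remains true.  After increasing $k$ by one, we may
therefore assume that $V(H)$ is partitioned into \emph{layers} $S_t$, $t\in T$,
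of size at most $k$, and that each edge lies in one layer or joins adjacent
layers.  Let $H_t$ be the subgraph induced by the layers at or below $t$.

A path in a rooted forest is \emph{vertical} if it joins a vertex to an
ancestor.  If the roots and some other nodes are marked, the \emph{block} of a
marked node consists of that node and the unmarked nodes of which it is the
nearest marked ancestor.

\subsection{Lane forests}

\begin{Def}
Let $J$ be a graph whose vertices lie in a pseudometric space.  A \emph{lane
forest} over $J$ is a rooted forest $F$ with a map $\pi:V(F)\to V(J)$ such that
fibres have bounded size, adjacent vertices have equal or adjacent images, and
vertical paths map to $O(\delta)$-straight sequences.

A pair of vertices is \emph{served} by $F$ if it is joined by an
$O(\delta)$-straight sequence of bounded length in which any two consecutive
terms are equal, adjacent in $J$, or the images of the ends of a vertical path.
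\end{Def}

By Lemma~\ref{L:insert}, if the consecutive pairs of an $O(\delta)$-straight
sequence of bounded length are served, so are its ends.

\begin{Lem}\label{L:jump}
Let $v_0,\ldots,v_n$ be $O(\delta)$-straight.  Suppose that we have boundedly
many sets $Z$, in each of which all pairs are served.  Suppose also that
$v_i,v_j$ is served whenever $j=i+1$, or none of $v_i,\ldots,v_j$ lies in any
$Z$.  Then $v_0,v_n$ is served.
\end{Lem}

\begin{proof}
Go to the first term lying in some $Z$, jump to the last term in that same set,
move on by one term, and repeat.  Each set is used at most once.
\end{proof}

\begin{Lem}\label{L:lanes}
Let $F$ be a lane forest over a subgraph $J$ of $H$.  Form $E$ from the disjoint
union of $J$ and $F$ by joining each $p\in V(F)$ to $\pi(p)$.
\begin{enumerate}
\item There are non-negative integer weights of size $O(\delta)$ on $E$ such
that $d_E\geq d$ on $V(J)$, and $d_E\leq d+O(\delta)$ on served pairs.
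\item For each $y\in V(J)$ there is a lane tree over $J$, with root over $y$,
which has a vertex over every $x$ such that $x,y$ is served by $F$.
\end{enumerate}
\end{Lem}

\begin{proof}
Let vertical paths be $C$-straight, with $C=O(\delta)$ an integer.  Let $h(p)$
be the largest $d$-distance from the image of the root to the image of $p$ or of
an ancestor of $p$.  Weight the edges of $F$ by the differences of $h$.  The
weight of a vertical path then differs by at most $2C$ from the distance between
the images of its ends.  Weight the edges of $J$ by $d$, and the edges $p\pi(p)$
by $2C$.  A path in $F$ is a union of two vertical paths, so an excursion into
$F$ is never a shortcut.  This proves (1).

For (2), take a tree of shortest paths to $y$ in $E$, and keep only the paths
from the vertices $x$ in question.  Each has weight $d(x,y)+O(\delta)$, while
$d_E(p,q)\geq d(\pi p,\pi q)-4C$ for all $p,q$.  So its image is
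$O(\delta)$-straight.
\end{proof}

\subsection{Routes}

We first deal with sequences which move up one layer at each step.  Consider any
rooted forest with disjoint layers $S_t$ of size at most $k$ in a pseudometric
space.  Fix a family of \emph{routes}.  These are $\delta$-straight sequences
having one term in each layer of a vertical path, listed upwards, and the family
is closed under taking intervals.  Let $J$ be the graph formed by consecutive
terms of routes.  A lane forest over $J$ is \emph{upright} if passing to the
parent always moves up one layer.

\begin{Lem}\label{L:thread}
Given some routes with the same last term $y$, there is an upright lane tree,
rooted over $y$, whose image is the set of their terms.
\end{Lem}

\begin{proof}
Put $\psi(x,x')=d(x,x')+d(x',y)-d(x,y)\geq0$.  This function satisfies the
triangle inequality, and $\psi(x,x')\leq\delta$ if $x$ precedes $x'$ on one of
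the given routes.  Using only these two properties, we construct a tree with
$\psi(\pi p,\pi q)=O(\delta)$ whenever $q$ is an ancestor of $p$.  This implies
that vertical paths are $O(\delta)$-straight.

Let $L_t$ be the set of terms of the given routes in $S_t$, and discard the
nodes where it is empty.  We use induction on $j=\max|L_t|$.  If $j=1$, take the
union of the routes.  Otherwise mark the top node.  Mark a node $t$, whose
nearest marked proper ancestor is $s$, if there is $z(t)\in L_s$ such that every
vertex of $L_t$ lies on a given route through $z(t)$.

For marked $s$ and $z\in L_s$, consider the given routes through $z$, restricted
to the block of $s$.  They use at most $j-1$ vertices of each layer, so
induction gives a tree $F_{s,z}$.  Now let $t$ be marked, with nearest marked
proper ancestor $s$, and let $v\in L_t$.  Let $v'$ follow $v$ on a given route
through $z(t)$, and join the root of $F_{t,v}$ to a vertex of $F_{s,z(t)}$ over
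$v'$.  This gives an upright tree with bounded fibres.

Suppose that the vertical path from $p$ to $q$ passes in turn through
$F_{s_1,z_1},\ldots,F_{s_n,z_n}$.  If $n\leq2$, the triangle inequality bounds
$\psi(\pi p,\pi q)$.  If $n\geq3$, then $z_{n-1}=z(s_{n-2})$.  A given route
through $\pi p$ meets $L_{s_{n-2}}$, so $\psi(\pi p,z_{n-1})\leq2\delta$.  Also
$\psi(z_{n-1},\pi q)=O(\delta)$ by the case $n=2$.
\end{proof}

\begin{Prop}\label{P:routes}
Some upright lane forest over $J$ serves the ends of every route.
\end{Prop}

\begin{proof}
We use induction on $k$, the case $k=0$ being empty.  Mark the roots.  Mark $t$
if no route meets both $S_t$ and the layer of its nearest marked proper
ancestor.  A route then meets at most two blocks, so it suffices to serve the
routes lying in one block.

For each marked $s$ and each $y\in S_s$, apply Lemma~\ref{L:thread} to the routes
ending at $y$.  Let $F$ be the disjoint union of these trees.  It has a vertex
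over the layer of every unmarked node.  We define new layers indexed by $F$: if
$\pi p\in S_t$, the layer of $p$ is a copy of $S_t\setminus\{\pi p\}$.  The new
routes along a vertical path of $F$ are the copies of the old routes, through
the same layers, which avoid the image of that path.  Induction gives an upright
lane forest serving them.  It projects to an upright lane forest $F'$ over $J$.

Consider a non-trivial route in one block.  Choose a vertex of $F$ over its
lowest layer, and let $R$ be the image of the path from this vertex to its root.
Then $R$ meets every layer of the route.  The first and last terms of the route
on $R$, if there are any, form a pair served by $F$.  The portions before and
after them are served by $F'$.  So $F\sqcup F'$ is the required forest.
\end{proof}

\subsection{Arches}\label{S:arches}

A path of $H$ can descend arbitrarily far before moving up a layer.  We need to
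prevent too many such excursions from overlapping.  An \emph{arch at $t$} is a
$\delta$-straight path in $H_t$ with both ends in $S_t$; single vertices are
allowed.

We process the nodes in order of depth.  At $t$, as long as some arch $\Gamma$
at $t$ has a pair of ends which is not yet \emph{claimed}, we choose it, and it
claims that pair.  It then continues recursively, as follows.  Whenever $\Gamma$
claims the ends of a subpath $P$ which is an arch at $s$, we put the vertices of
$P\cap S_s$ into a set $V_\Gamma$.  Each component of $P-S_s$ is an arch at a
child of $s$.  If its pair of ends is unclaimed, $\Gamma$ claims it and
continues.  Otherwise the component is called a \emph{hole} of $\Gamma$.

Say that $\Gamma$ is \emph{alive} at the nodes where it claims a pair.  These
nodes form a subtree, and at most $k^2$ chosen arches are alive at any node.
Put
\[
 W_t=V(H_t)\cap\bigcup\{V_\Gamma:\Gamma\text{ is alive at }t\},
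\]
and note that $S_t\subset W_t$.  Let $F_t$ be the disjoint union, over the
arches $\Gamma$ alive at $t$, of the components of $\Gamma[V_\Gamma]\cap H_t$,
each rooted at an end.  This is a lane forest over $H[W_t]$.

\begin{Lem}\label{L:arches}
The set $W_t$ is a union of at most $k^3$ sets, in each of which all pairs are
served by $F_t$ over $H[W_t]$.  The ends of any arch at $t$ lie in one of these
sets.
\end{Lem}

\begin{proof}
Take the sets $V_\Gamma\cap P$, where $\Gamma$ is alive at $t$ and $P$ is a
component of $\Gamma\cap H_t$.  Each such $P$ meets $S_t$, which gives the bound
$k^3$.  The last assertion holds because the ends of every arch at $t$ are
claimed.

To see that pairs are served, use induction on the order in which the arches
alive at $t$ were chosen.  Let $x,y\in V_\Gamma\cap P$.  A hole of $\Gamma$
between $x$ and $y$ is an arch at a node $s$ at or below $t$, and its ends were
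claimed by an earlier arch $\Gamma'$.  This arch was chosen at or above $t$ and
is alive at $s$, so it is alive at $t$.  The two ends of the hole thus lie in one
of the sets belonging to $\Gamma'$.  Delete the interiors of the holes from
$\Gamma[x,y]$, and apply Lemma~\ref{L:jump} with the sets of the earlier arches.
\end{proof}

For a subtree $I$ of $T$ put $W_I=\bigcup_{t\in I}W_t$.  An \emph{$I$-path} is a
$\delta$-straight path in $H_s$ from $S_t$ to $S_s$, where $s,t\in I$ and $t$ is
at or below $s$.

\begin{Prop}\label{P:subtree}
For every subtree $I$, some lane forest over $H[W_I]$ serves the ends of all
$I$-paths.
\end{Prop}

\begin{proof}
If $I$ is a single node, this is Lemma~\ref{L:arches}.  In general let $r$ be the
top of $I$, and call a chosen arch \emph{young} if it is not alive at $r$.  We
use induction on the largest number $n\leq k^2$ of young arches alive at a node
of $I$.

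Mark $r$.  Mark $t\in I$ if no young arch is alive both at $t$ and at its nearest
marked proper ancestor.  Let $I_m$ be the block of a marked node $m$.  If $n=0$,
each block is a single node.  If $n>0$, then at each node of $I_m$ at most $n-1$
arches are alive which are not alive at $m$.  In either case we have a lane
forest $F^m$ over $H[W_{I_m}]$ serving the $I_m$-paths.

Let $P$ be an $I$-path from $S_t$ to $S_s$.  For each marked node $m$ strictly
below $s$ and at or above $t$, let $x_m\in S_m$ be the last vertex of $P$ before
it first leaves $H_m$.  Deleting from $P$ the edge following each $x_m$ leaves
pieces, each of which is an $I_{m'}$-path for some $m'$.  Take the sequences
$(x_m)$ and their intervals as routes in the tree of marked nodes.
Proposition~\ref{P:routes} gives an upright lane forest $F$ serving them.  If
$x$ and $y\in S_m$ are consecutive terms of a route, then $x$ has a neighbour
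$x'$ in $H$ such that $x',y$ is served by $F^m$.

We now realize $F$ in $H$.  For each vertex $q$ of $F$, lying over $y\in S_m$,
take a copy of the tree which Lemma~\ref{L:lanes}(2) gives for $F^m$ and $y$.  If
$p$ is a child of $q$ lying over $x$, join the root of the copy for $p$ to a
vertex over $x'$ in the copy for $q$.  Keep only the roots of the copies and the
vertical paths between them, and call the result $F'$.  By
Lemma~\ref{L:insert}, its vertical paths are $O(\delta)$-straight.  The disjoint
union $F''$ of $F'$ and all the $F^m$ serves the ends of every $I$-path.  It has
all the properties of a lane forest over $H[W_I]$, except that its fibres may be
too large.

The fibre over a vertex $z$ has size at most a constant times the number of $m$
with $z\in W_{I_m}$.  Suppose that $z\notin W_r$.  If $z\in W_t$ with $t\in I_m$,
then $t$ is on the path from $r$ to the node of $z$, and some young arch $\Gamma$
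with $z\in V_\Gamma$ is alive at $t$.  There are at most $k^2$ possibilities for
$\Gamma$.  Each is alive on an interval of this path containing at most one
marked node, and so meeting at most two blocks.  Hence the fibre over $z$ is
bounded.

Finally delete from $F''$ the vertices over $W_r$, and add $F_r$.  This gives a
lane forest.  By Lemmas~\ref{L:arches} and~\ref{L:jump}, it serves the images of
the ends of each vertical path of $F''$.  It therefore serves all $I$-paths.
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Part (1) follows from Theorem~\ref{T:two}.  For part (2), apply
Proposition~\ref{P:subtree} with $I=T$.  Splitting a $\delta$-straight path at a
vertex in its highest layer gives two $T$-paths, so all pairs of vertices are
served.  The graph $E$ of Lemma~\ref{L:lanes} is therefore an emulator.  The
preimages of the layers partition $E$ into sets of bounded size, with edges only
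within a set or between sets adjacent in $T$.  So $E$ has bounded tree-width.
\end{proof}

\section{The counterexamples}\label{S:examples}

In this section an edge of length $n$ stands for a path with $n$ unit edges.
For each integer $K\geq1$ we construct a finite connected graph $G_K$ with a
matching of edges of length one, the \emph{rungs}.  To get $G$, join each $G_K$
to $G_{K+1}$ by a single edge.  These edges affect neither planarity nor our
bound on the tree-width, and no path between vertices of $G_K$ leaves $G_K$.

An additive quasi-isometry from $G$ to a graph $Y$ gives a $(1,K)$-quasi-isometry
$\phi:V(G)\to V(Y)$ for every large $K$, and we then work in $G_K$.  The
arguments apply equally with $G_K$ in place of $G$, so the principle fails for
finite graphs as well.  For $S\subset V(G)$, let $S^*$ be the
$7K$-neighbourhood of $\phi(S)$.

\begin{Lem}\label{L:transfer}
If $S$ is connected, so is $S^*$.  If $d_G(S,S')>16K$, then $S^*$ and $S'^*$ are
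disjoint and non-adjacent.  Each vertex of a geodesic from $\phi(x)$ to $\phi(y)$
lies in $Q^*$ for some path $Q$ from $x$ to $y$ of length at most $d_G(x,y)+5K$.
\end{Lem}

\begin{proof}
The first two assertions are immediate.  If $p$ is on the geodesic and
$d_Y(p,\phi(z))\leq K$, then $d_G(x,z)+d_G(z,y)\leq d_G(x,y)+5K$.  Erasing loops
from a shortest walk through $z$ leaves a path $Q$ within $5K$ of $z$.  So
$p\in Q^*$.
\end{proof}

\subsection{The planar example}

Let $n=2^m$.  For a function $f$ on $\{0,\ldots,n-1\}^2$, and $x<x'$, $y<y'$,
put
\[
 \Delta f=f(x,y)+f(x',y')-f(x,y')-f(x',y).
\]
The \emph{Monge inequality} is $\Delta f\leq0$.  The next lemma says that a
function can satisfy it up to an error of one and still be far from every
function satisfying it exactly.

\begin{Lem}\label{L:monge}
There is an integer function $f$, with $f(x,0)=0$ and $\Delta f\geq-1$
everywhere, which has the following property.  If $\Delta D\leq0$ everywhere and
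$M,M'$ are real, then for some $x,y$
\[
 \bigl|D(x,y)-M(x+y)-M'+f(x,y)\bigr|\geq m/4.
\]
\end{Lem}

\begin{proof}
Write $x=\sum_{a<m}x_a2^a$ in binary, and similarly for $y$.  Put
$f=m\Phi-\beta$, where
\[
 \Phi(x,y)=\sum_{j=0}^m\Bigl\lfloor\frac x{2^j}\Bigr\rfloor
 \Bigl\lfloor\frac y{2^{m-j}}\Bigr\rfloor,\qquad
 \beta(x,y)=\sum_{a=0}^{m-1}x_ay_{m-1-a}.
\]
Each term of $\Phi$ has $\Delta\geq0$, and $\Delta\beta\leq m$.  Let $a$ be the
highest digit in which $x,x'$ differ, and $b$ the highest in which $y,y'$ differ.
If $a+b\geq m$, the term $j=a$ gives $\Delta\Phi\geq1$.  If $a+b<m$, at most one
term of $\beta$ contributes, so $\Delta\beta\leq1$.  Thus $\Delta f\geq-1$.

For $0\leq j\leq m$, let $\pi_j(x)$ be obtained by complementing the digits
$x_0,\ldots,x_{j-1}$ and then reversing the order of all $m$ digits.  Write
$\langle D\rangle_j$ for the average of $D(x,\pi_j(x))$ over $x$.  If $x<x'$
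differ only in digit $j$, then $\pi_j(x)<\pi_j(x')$, and $\pi_{j+1}$ exchanges
these two values.  So $\Delta D\leq0$ gives
$\langle D\rangle_j\leq\langle D\rangle_{j+1}$, and hence
$\langle D\rangle_0\leq\langle D\rangle_m$.

The two factors in any term of $\Phi(x,\pi_j(x))$ depend on disjoint sets of
digits of $x$.  So $\langle\Phi\rangle_j$ does not depend on $j$, and neither
does $\langle x+y\rangle_j$.  But $\langle\beta\rangle_0=m/2$ and
$\langle\beta\rangle_m=0$.  The function inside the absolute value thus has
averages over $\pi_0$ and $\pi_m$ differing by at least $m/2$.
\end{proof}

Take $m=4K+1$, and let $M$ be much larger than $K$ and $n^2\max|f|$.  Form
disjoint \emph{rows} and \emph{columns}
\[
 s_x,p_{x,0},\ldots,p_{x,n-1},\qquad t_y,q_{0,y},\ldots,q_{n-1,y}
 \qquad(0\leq x,y<n),
\]
and join $p_{x,y}$ to $q_{x,y}$ by a rung.  The edge $p_{x,y-1}p_{x,y}$ has length
$M-f(x,y)+f(x,y-1)$.  The other edges of rows and columns have length $M$.

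\begin{Lem}\label{L:grid}
In this graph, $d(s_x,t_y)=M(x+y+2)+1-f(x,y)$.
\end{Lem}

\begin{proof}
The path along row $x$ and then column $y$ has this length.  Since $M$ is large,
a shortest path only moves along rows with increasing second index and along
columns with decreasing first index.  Suppose that it uses rows
$x=x_0>\dots>x_j$, following row $x_i$ from column $y_i$ to column $y_{i+1}$.
Here $y_0=0$ and $y_{j+1}=y$.  It crosses $2j+1$ rungs, so its length is
\[
 M(x+y+2)+2j+1-\sum_{i=0}^j\bigl(f(x_i,y_{i+1})-f(x_i,y_i)\bigr).
\]
As $\Delta f\geq-1$, replacing $x_i$ by $x$ decreases each term with $i\geq1$ by
at most one.  So the sum is at most $f(x,y)+j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:planar}]
Add to this graph paths $s_0\ldots s_{n-1}$ and $t_0\ldots t_{n-1}$ made of
\emph{very long} edges, much longer than all its other edges together.  Call the
result a \emph{gadget}.  With its rungs contracted it can be drawn in a disc,
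with $s_{n-1},s_0,t_0,t_{n-1}$ in this order on the boundary.

Draw the complete graph on $K$ vertices in the plane, with finitely many
crossings, each between two distinct edges.  Replace each crossing by a gadget,
so that one edge arrives at $s_0$ and leaves at $t_{n-1}$, and the other arrives
at $s_{n-1}$ and leaves at $t_0$.  Make all remaining arcs of the drawing very
long edges.  This is $G_K$, and contracting its rungs gives a planar graph.

In each gadget apply Lemmas~\ref{L:monge} and~\ref{L:grid} to
$D(x,y)=d_Y(\phi(s_x),\phi(t_y))$.  Since $K<m/4$, there are $x<x'$ and $y<y'$
with $\Delta D>0$.  A geodesic from $\phi(s_x)$ to $\phi(t_{y'})$ is then
disjoint from a geodesic from $\phi(s_{x'})$ to $\phi(t_y)$, since exchanging
their ends at a common vertex would give $\Delta D\leq0$.

Route the first edge through the gadget by using $(s_0\ldots s_x)^*$, the first
geodesic, and $(t_{y'}\ldots t_{n-1})^*$.  Route the second by using
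$(s_{n-1}\ldots s_{x'})^*$, the second geodesic, and $(t_y\ldots t_0)^*$.  A path
from $s_x$ to $t_{y'}$ within $5K$ of being shortest uses no very long edge, and
so uses no edge at any other $s_i$ or $t_i$.  By Lemma~\ref{L:transfer}, the
first geodesic therefore avoids the sets used for all other edges.  The same
holds for the second.

For each original vertex take $B^*$, where $B$ is the ball of radius $20K$ about
it.  For each remaining arc take $P^*$, where $P$ is its part outside the
interiors of these balls.  We obtain disjoint connected branch sets in $Y$,
joined in pairs by disjoint connected sets which avoid the other branch sets.  So
$Y$ has a complete minor on $K$ vertices, and $K$ is arbitrarily large.
\end{proof}

\subsection{The example of bounded tree-width}

We first fix some finite data, independent of $K$.  Let $A$ and $B$ be disjoint
sets of seven \emph{labels}.  Let $\mathcal C$ be the set of vectors in
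$\{0,2\}^{A\cup B}$ with exactly two zeros in each of $A$ and $B$, and put
$N=|\mathcal C|$.  A \emph{type} is a triple $(a,b,\theta)\in A\times
B\times\{-1,1\}$.  A \emph{switch} consists of $c,c^*\in\mathcal C$, labels
$a,a'\in A$ and $b,b'\in B$, and a sign $\tau$, such that
\[
 c_a=c_{b'}=2,\qquad c_{a'}=c_b=c^*_a=c^*_{b'}=0.
\]
Its \emph{inputs} are the types $(a,b,1-c^*_b)$ and $(a',b',c^*_{a'}-1)$.  Its
\emph{outputs} are the pairs $(c;(a,b',\tau))$ and $(c^*;(a',b,-\tau))$.

\begin{Lem}\label{L:switches}
There are an integer $\mu\geq1$ and a finite list $\mathcal S$ of switches, with
repetitions, in which each pair consisting of a vector and a type occurs $\mu$
times as an output, and each type occurs $\mu N$ times as an input.
\end{Lem}

\begin{proof}
Choose a random switch as follows.  Let $(c^*_{a'},c^*_b)$ be $(2,2)$, $(2,0)$,
$(0,2)$, $(0,0)$ with probabilities $1,20,20,8$ over $49$, and choose uniformly
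subject to this.  In the first output the vector always has values $(2,2)$ at the
two labels.  So in a random one of the two outputs the four values occur with
probabilities $25,10,10,4$ over $49$.  These are the probabilities for a
uniformly random vector and type.  The sign is uniform and independent of the
rest.  Also $\operatorname{Sym}(A)\times\operatorname{Sym}(B)$ preserves the
distribution and is transitive on outputs with given values and sign.  Hence the
outputs are uniformly distributed.

The two inputs have sign $+1$ with probabilities $28/49$ and $21/49$.  By the
same symmetry the inputs are uniformly distributed.  Now clear denominators and
note that there are as many inputs as outputs.
\end{proof}

Put $m=2K+2$.  Take the rooted tree of depth $m$ in which each non-leaf node
$\sigma$ has children $\sigma c$, $c\in\mathcal C$.  Give each node $\mu$
vertices of each type, called \emph{tokens}.  For each non-leaf $\sigma$ and each
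switch in $\mathcal S$, choose tokens $s,s'$ of $\sigma$ with the input types,
and tokens $t$ of $\sigma c$ and $t^*$ of $\sigma c^*$ with the output types.  By
Lemma~\ref{L:switches} we can use each token of $\sigma$ exactly $N$ times, and
each token of a child exactly once.  Join $t$ to $t^*$ by a rung.  Add
\emph{long} edges $t^*s$ and $ts'$, of lengths $l$ and $l'$ which we now specify.

Put $\epsilon_i=20K\cdot10^{m-i}$.  Define vectors $\xi^\sigma$ by taking zero at
the root and $\xi^{\sigma c}=\xi^\sigma+\epsilon_ic$, where $i$ is the depth of
$\sigma$.  To each token $s$ of $\sigma$, of type $(a,b,\theta)$, we assign
integers $h_a(s),h_b(s)$ with
\begin{equation}\label{E:potential}
 h_a(s)-h_b(s)=\xi^\sigma_a-\xi^\sigma_b+\epsilon_i\theta.
\end{equation}
At the root choose them arbitrarily.  At a switch put
\begin{align*}
 h_a(t)&=h_a(s)+l,& h_{b'}(t)&=h_{b'}(s')+l',\\
 h_b(t^*)&=h_b(s)+l,& h_{a'}(t^*)&=h_{a'}(s')+l'.
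\end{align*}
Take $l=M$, and choose $l'$ so that \eqref{E:potential} holds for $t$.  It then
holds for $t^*$ as well.  Indeed, its left sides for $t,t^*$ have the same sum as
those for $s,s'$.  So do its right sides, because $c_a=c_{b'}$ and the input
signs add up to $c^*_{a'}-c^*_b$.  The differences $l'-M$ do not depend on $M$.
We take $M$ much larger than $K$ and than $m$ times any of these differences.

Let $H_0$ be the graph obtained by contracting the rungs.  If $y$ is a label of a
leaf token, its \emph{$y$-path} goes up to a root token, moving at each step to
the input of the current switch which has the label $y$.

\begin{Lem}\label{L:unique}
Any other path in $H_0$ with the same ends as a $y$-path is longer by at least
$10K$.
\end{Lem}

\begin{proof}
Since $M$ is large, we need only consider ascending paths.  Such a path passes
through tokens $s_m,\ldots,s_0$ of the nodes $\sigma_m,\ldots,\sigma_0$ above the
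given leaf.  Put $\xi=\xi^{\sigma_m}+2\epsilon_m\mathbf 1_y$.  For a token $s$ of
$\sigma_i$, of type $(a,b,\theta)$, let
\[
 \Phi(s)=\min\bigl(h_a(s)-\xi_a,\ h_b(s)-\xi_b\bigr).
\]
By \eqref{E:potential}, the first term minus the second is
\[
 \epsilon_i(\theta-\gamma_a+\gamma_b)\pm\tfrac29\epsilon_i,
\]
where $\sigma_{i+1}=\sigma_i\gamma$ for $i<m$, and $\gamma=2\cdot\mathbf 1_y$ for
$i=m$.  The bracket is odd.  So the minimum is attained, with a margin of at
least $10K$, at one label, which we say that $s$ \emph{prefers}.

The token $s_m$ prefers $y$.  For the two inputs of a switch, the brackets are
$-1-c^*_b<0$ and $1+c^*_{a'}>0$ when $\gamma=c$.  They are $1$ and $-1$ when
$\gamma=c^*$.  In all four cases the input prefers the label which it shares with
the output in the child $\gamma$.  Thus $s_{i-1}$ prefers the label $y'$ which it
shares with $s_i$, and the edge between them has length
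\[
 h_{y'}(s_i)-h_{y'}(s_{i-1})=h_{y'}(s_i)-\xi_{y'}-\Phi(s_{i-1}).
\]
This equals $\Phi(s_i)-\Phi(s_{i-1})$ if $s_i$ prefers $y'$, and is larger by at
least $10K$ otherwise.  Only the $y$-path has equality at every step.
\end{proof}

Let $k\geq2|\mathcal S|+1$.  We add edges which bring the tree-width up to $k$.
For a non-leaf node $\sigma$, let $X_\sigma$ be the set of the $|\mathcal S|$
contracted rungs of its switches.  Let $X_\sigma^+$ be the corresponding set for
its parent, or the set of root tokens if $\sigma$ is the root.  Extend $X_\sigma$
by new vertices to a set $Z_\sigma$ of size $k$, and add two more vertices
$u_\sigma^\pm$.  Using very long edges, make $Z_\sigma\cup\{u^+_\sigma\}$ and
$Z_\sigma\cup\{u^-_\sigma\}$ cliques, join $u^+_\sigma$ to all of $X^+_\sigma$,
and join $u^-_\sigma$ to all of $X_{\sigma'}$ for each non-leaf child $\sigma'$.

The resulting graph has tree-width at most $k$.  Indeed, before subdivision we
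may take as bags these cliques, the sets
$X_\sigma\cup X_{\sigma'}\cup\{u^-_\sigma,u^+_{\sigma'}\}$, and
$X^+_\sigma\cup X_\sigma\cup\{u^+_\sigma\}$ for the root.  To obtain $G_K$,
restore the rungs, attaching each very long edge to either end.

For a leaf token $t$, let $Q_t$ be the path in $G_K$ which ascends to a root
token by long edges only.  Let $R_t$ be the ascending path which starts with the
same edge but crosses the rung at each depth $m-1,\ldots,1$.  In $H_0$ the first
is the path of the $B$-label of $t$.  The second is the path of the $A$-label of
the other end of the rung at $t$.  Since $m-1\leq10K$, Lemma~\ref{L:unique} shows
that both are geodesics in $G_K$.  It also shows that every other path with the
ends of $Q_t$ is longer by more than $5K$.  Choose a geodesic $P_t$ in $Y$
between the images of the ends of $Q_t$.  By Lemma~\ref{L:transfer},
$P_t\subset Q_t^*$.

\begin{Lem}\label{L:meet}
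Suppose that $Y$ has tree-width at most $k$.  Let $Q_{t_1}$ and $Q_{t_2}$ pass
through opposite ends of a rung $x$ at a depth between $1$ and $m-1$.  Let $S$ be
the $20K$-neighbourhood of $x$.  Then $P_{t_1}$ and $P_{t_2}$ meet in $S^*$.
\end{Lem}

\begin{proof}
Let $x\in X_\sigma$, and let $E_j$ be the union of the two long edges of
$Q_{t_j}$ at $x$.  Join the parts of the two paths above $E_1,E_2$ through
$u_\sigma^+$, and let $S^+$ be the $20K$-neighbourhood of the resulting connected
set.  Define $S^-$ similarly, using the parts below and $u_\sigma^-$.  Each
$P_{t_j}$ has a subpath from $(S^-)^*$ to $(S^+)^*$ whose interior $P_j^\circ$
avoids both sets.  Then $P_j^\circ\subset E_j^*$.  By Lemma~\ref{L:transfer},
$P_j^\circ$ meets $S^*$, because deleting $S$ splits $Q_{t_j}\cup S^-\cup S^+$
into two parts more than $16K$ apart.  Likewise $E_1^*\cap E_2^*\subset S^*$,
because the four far ends of the long edges are distinct in $H_0$.

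Suppose that the geodesics do not meet in $S^*$.  Then $P_1^\circ$ and
$P_2^\circ$ are disjoint.  So the connected set $S^*\cup P_1^\circ\cup P_2^\circ$
splits into two adjacent connected sets $V_1\supset P_1^\circ$ and
$V_2\supset P_2^\circ$.  Take as further branch sets $(S^\pm)^*$ and the sets
$B^*$, where $B$ is the $20K$-neighbourhood of a member of
$Z=Z_\sigma\setminus\{x\}$.  Join them along the very long edges, as in the proof
of Theorem~\ref{T:planar}.  This gives a minor $J$ of $Y$ on the $k+3$ vertices
$Z\cup\{u^+,u^-,v_1,v_2\}$.  In it $Z$ is a clique, each $u^\pm$ is adjacent to
$Z\cup\{v_1,v_2\}$, the vertices $v_1,v_2$ are adjacent, and each member of $Z$
is adjacent to $v_1$ or $v_2$.

A finite graph of tree-width at most $k$ has a vertex of degree at most $k$ which
can be deleted, after making its neighbours a clique, leaving tree-width at most
$k$.  In $J$ only $v_1$ and $v_2$ can have degree at most $k$, and deleting
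either in this way leaves $K_{k+2}$.  This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:width}]
Suppose that $Y$ has tree-width at most $k$.  Each token at depth $i$ lies on
$N^{m-i}$ of the paths $Q_t$.  At each rung of depth $1\leq i\leq m-1$, pair the
paths through one end with those through the other.  Exchanging the upper parts
of paired paths at all these rungs turns the family $(Q_t)$ into the family
$(R_t)$.  So if there are $n$ leaf tokens,
\[
 \sum_t|R_t|=\sum_t|Q_t|+(m-1)n.
\]
For each pair, choose a common vertex of the corresponding geodesics $P_t$ by
Lemma~\ref{L:meet}.  As $M$ is much larger than $K$, these vertices occur along
each $P_t$ in order of depth.  Making the same exchanges at these vertices gives
walks in $Y$, of total length $\sum|P_t|$, which join the images of the ends of
the geodesics $R_t$.  Therefore
\[
 \sum_t\bigl(|R_t|-K\bigr)\leq\sum_t|P_t|\leq\sum_t\bigl(|Q_t|+K\bigr).
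\]
This gives $m-1\leq2K$, contrary to the choice of $m$.
\end{proof}

\begin{Rem}
The principle of Nguyen--Scott--Seymour thus holds for the class of connected
graphs of tree-width at most $k$ when $k\leq2$, and fails when
$k\geq2|\mathcal S|+1$.  We have not tried to reduce this constant, and we do not
decide the intermediate values, starting with $k=3$.  Nor do we determine the
best function $\kappa$.
\end{Rem}

\end{document}
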